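\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\Bh}{\mathbf h}
\newcommand{\ar}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\sm}{\setminus}
\newcommand{\di}{\partial}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\depth}{\operatorname{depth}}
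\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Feigenbaum parameters with Julia sets of positive area]
{Hausdorff dimension of Feigenbaum parameters with Julia sets of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every degree $d\ge2$, the parameters $c$ for which $z\mapsto z^d+c$ is a
Feigenbaum map with a Julia set of positive Lebesgue measure form a set of
Hausdorff dimension strictly greater than one. This holds in every neighborhood
of every bifurcation parameter. For $d=2$ the known bound was $1/2$. The proof
rests on a universal lower bound for multipliers of postcritically finite maps.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Renormalization theory gives a detailed picture of the small-scale structure of
an infinitely renormalizable map with bounded combinatorics, but it leaves the
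size of the Julia set undecided. Avila and Lyubich showed that this size depends
on the combinatorics: the Julia set of a quadratic Feigenbaum polynomial can have
Hausdorff dimension less than two \cite{AL1}, and it can have positive area
\cite{AL2}. They also showed that the parameters of the second kind form a set of
Hausdorff dimension at least $1/2$. The purpose of this paper is to raise that
bound above $1$, and to do so in every degree.

\subsection{Feigenbaum maps}

Fix $d\ge2$, let $f_c(z)=z^d+c$, and let $\MM$ be the connectedness locus of this
family. A \emph{unicritical polynomial-like map} is a proper holomorphic map
$g:U\to V$ of degree $d$ between Jordan disks $U\Subset V$ with a single critical
point \cite{DH}. Its filled Julia set $K(g)$ consists of the non-escaping points,
and $J(g)=\di K(g)$. A \emph{renormalization} of period $N$ is a restriction of
$g^N$ around the critical point which is again such a map and has connected Julia
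set. We call $g$ a \emph{Feigenbaum map} if it has renormalizations of periods
$N_1<N_2<\dots$ with bounded ratios $N_{k+1}/N_k$, whose fundamental annuli have
moduli bounded away from zero.

\begin{thm}\label{main}
For every $d\ge2$ there is $\sigma_d>1$ with the following property. In any open
set that meets $\di\MM$, the parameters $c$ such that $f_c$ is a Feigenbaum map
and $\area J(f_c)>0$ form a set of Hausdorff dimension at least $\sigma_d$.
\end{thm}

Since all degrees are covered, McMullen's universality theorem carries the result
to arbitrary families.

\begin{thm}\label{rational}
Consider a holomorphic family of rational maps over a disk, and an open set that
meets its bifurcation locus. This open set contains a set of Hausdorff dimension
greater than $1$ on which some iterate of the map has a Feigenbaum
polynomial-like restriction with a Julia set of positive area.
\end{thm}

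The main new tool is an inequality that goes in the direction opposite to
Yoccoz's.

\begin{thm}\label{multiplier}
There is an absolute constant $\kappa>0$ with the following property. Let $f$ be
a rational map of degree at least two. Let $P$ be a set of $k\ge3$ points that
contains the critical values and satisfies $f(P)\subset P$. If $\alpha\in P$ is a
fixed point with multiplier $\la\ne0$, then $\log|\la|\ge\kappa/k^2$.
\end{thm}

\subsection{Relation to earlier work}

\subsubsection{The area problem}
The first nowhere dense polynomial Julia sets of positive area are due to Buff
and Ch\'eritat \cite{BC}. Feigenbaum examples were constructed by Avila and
Lyubich \cite{AL2} with primitive combinatorics, and by Dudko and Lyubich
\cite{DL1} with satellite combinatorics. Qiao and Qu gave non-renormalizable
cubic examples \cite{QQ1} and arithmetic conditions for neutral quadratic ones
\cite{QQ2}. We know of no earlier unicritical Feigenbaum example of degree
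$d\ge3$.

\subsubsection{Size in the parameter plane}
To our knowledge, the bound $1/2$ of \cite{AL2} has not been improved, and the
best lower bound for the dimension of \emph{all} quadratic Feigenbaum parameters
was Lyubich's bound $1$ \cite{L2}. Theorem~\ref{main} goes past both.

The value $1$ is a natural threshold. A quadratic Julia set of positive area
requires either a neutral cycle or infinitely many renormalizations (Lyubich
\cite{L1}, Shishikura), and neutral parameters lie on countably many curves. So
the dimension of the whole positive area locus is carried by its infinitely
renormalizable part.

\subsubsection{Methods}
The earlier Feigenbaum examples rely on near-parabolic \cite{IS} or pacman
\cite{DLS} renormalization at a fixed rotation number. We need estimates that are
uniform over all rotation numbers. Uniform bounds for neutral quadratic
polynomials are available \cite{DL2,DLL}, but we have to leave the main cardioid,
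and we use Theorem~\ref{multiplier} instead. Its proof compares hyperbolic areas,
in the spirit of the method of Ye \cite{Y}; see also \cite{P,Li}. A lower bound
of order $q^{-2}$ for the size of the $1/q$-limbs appears in
\cite[Proposition 6.1]{Ka}.

Several other ideas are borrowed. Rescaled limits of first return maps were
studied in \cite{M1,DLS,DL1,DLL}. Our small copies of $\MM$ come from McMullen's
cascade argument \cite{M2}. The mechanism by which a nearby Siegel disk traps
escaping orbits comes from \cite{M1,BC,AL2}.

\subsection{Strategy}

Near each rational point $p/q$ of the boundary of the main hyperbolic component
we find a small copy of $\MM$ of size comparable to $q^{-2}$, with bounds
independent of $p/q$. The series $\sum_{p/q}q^{-2}$ diverges, so nesting these
copies gives dimension greater than $1$, even if a fixed factor in size is lost
at each step. We spend this factor on one extra renormalization, close to the
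golden mean Siegel parameter, which restores the area lost at the previous step.

The uniformity comes from the attracting side. When the multiplier of the fixed
point is $\exp(2\pi ip/q-1/q^2)$, the critical orbit is an explicit lattice in
the linearizing coordinate. By Theorem~\ref{multiplier}, its first $4q$ points
move holomorphically across the boundary of the component and a distance of order
$q^{-2}$ beyond it (\S\ref{sec:mult}). This gives a limiting family for the
rescaled $q$-th iterates (\S\ref{sec:limits}), in which we locate the copies
(\S\ref{sec:windows}). Area and dimension are estimated in \S\ref{sec:area}.

\subsection{Terminology and notation}

We write $\D(z,r)$ for a round disk, $\D_r=\D(0,r)$ and $\D=\D_1$. The critical
orbit is $x_k=f^k(0)$. The letter $\nu$ denotes a $d$-th root of unity other than
$1$. The symbols $\lesssim$, $\asymp$ and the words \emph{bounded} and
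\emph{definite} refer to constants that may depend on $d$ and on constants fixed
earlier, but never on $p/q$. We abbreviate quasiconformal to qc, and use freely
that qc homeomorphisms of $\C$ are quasisymmetric.

\section{Polynomial-like maps}\label{sec:pl}

\subsection{Standard families}

Let $R\ge100$. A holomorphic family
\[
 g_\xi(z)=z^d+\xi+h(\xi,z),\qquad |\xi|,|z|<R,
\]
is \emph{$(R,\eps)$-standard} if $|h|\le\eps$ and $h=O(z^{d+1})$. For small
$\eps$ and $|\xi|<10$, the map $g_\xi$ is polynomial-like over $\D_{R/2}$. Let
$\MM(g)\subset\D_3$ be the connectedness locus. Put
\[
 \alpha(\theta)=d^{-1/(d-1)}e^{2\pi i\theta/(d-1)},\qquad
 c(\theta)=\alpha(\theta)-\alpha(\theta)^d .
\]
Then $\alpha(\theta)$ is a fixed point of $f_{c(\theta)}$ with multiplier
$e^{2\pi i\theta}$, and $c(\theta)$ is univalent near $[1/4,3/4]$. The following
facts are known \cite{DH,M2}.

\begin{lem}\label{straight}
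There is $\eps_0>0$ such that every $(100,\eps_0)$-standard family $g$ has the
following properties.

{\rm(i)} There are a continuous map $\chi:\D_{10}\to\C$ and $2$-qc homeomorphisms
$\Phi_\xi$ of $(\C,0)$ such that $\Phi_\xi\circ g_\xi=f_{\chi(\xi)}\circ\Phi_\xi$
on $\D_{50}$. They are within $1/10$ of the identity on $\D_{10}$ and $\D_{50}$
respectively. For $\xi\in\MM(g)$ the conjugacy is hybrid.

{\rm(ii)} The map $\chi:\MM(g)\to\MM$ is a homeomorphism, and its inverse extends
to a $2$-qc homeomorphism $\Upsilon$ of $\C$.

{\rm(iii)} $\Upsilon$ is uniformly bi-Lipschitz on the arc $c([1/4,3/4])$.
\end{lem}

\begin{proof}
Cut $h$ off between the circles of radii $50$ and $60$. Each orbit of the
resulting map meets this annulus at most once, and the dilatation there is
$1+O(\eps_0)$. Straightening gives $\Phi_\xi$ and $\chi$. Part (ii) is proved in
\cite[\S4]{M2}.

Outside $\MM(g)$, the Beltrami coefficients depend continuously on $\xi$ almost
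everywhere, so $\chi$ is continuous there. At $\xi\in\di\MM(g)$, any limit value
of $\chi$ is close to $\chi(\xi)\in\di\MM$ and qc conjugate to it. It therefore
equals $\chi(\xi)$, as in \cite{DH}.

Finally, $\Upsilon(c(\theta))$ is the parameter at which the fixed point of $g$
near $\alpha(\theta)$ has multiplier $e^{2\pi i\theta}$. By the Implicit Function
Theorem, this curve is $C^1$-close to $c(\theta)$.
\end{proof}

From now on, \emph{standard} means $(100,\eps_0)$-standard.

\subsection{Windows}

Let $F_t$ be the family $f_c$ or a standard family. An \emph{$(R,\eps)$-window}
of period $N\ge2$ is a parameter domain $\La$ with a conformal map
$\Xi:\D_R\to\La$ and a holomorphic function $\beta=\beta(\xi)$, $|\beta|>R$, such
that the \emph{return maps} $g_\xi(z)=\beta F^N_{\Xi(\xi)}(z/\beta)$ form an
$(R,\eps)$-standard family. Its \emph{copy} is $\MM_\La=\Xi(\MM(g))$, and its
\emph{center} is $\Xi(0)$.

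\begin{lem}\label{persist}
If $R_1$ is large and $\eps_1$ is small, the following holds. Let
$\La\subset\D_3$ be an $(R_1,\eps_1)$-window of the family $f_c$, and let $g$ be
a standard family. Then $g$ has a $(100,\eps_0)$-window $\La'\subset\D_4$ of the
same period, with copy $\Upsilon(\MM_\La)$. On this copy, the return maps of
$g_\xi$ and $f_{\chi(\xi)}$ are hybrid equivalent.
\end{lem}

\begin{proof}
Let $t=\Xi^{-1}(\chi(\xi))$, and consider those $\xi$ for which $|t|\le R_2$.
Write $g_\xi^N(z)=B+Az^d+\dots$, and put $\beta'=A^{1/(d-1)}$, $\xi'=\beta'B$.

Keep $R_2$ fixed and let $R_1\to\infty$, $\eps_1\to0$. By compactness of
normalized $2$-qc maps, every limit of the rescaled maps $g_\xi^N$ is an entire
function which is $2$-qc conjugate to some $z^d+t$. Hence it is a unicritical
polynomial. So for suitable $R_1,\eps_1$ we have $|\beta'|>100$, and
$\beta'g_\xi^N(z/\beta')$ is $\eps_0$-close to $z^d+\xi'$ on $\D_{100}$.

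For $z^d+t$, the ratio of the second iterate of $0$ to the first is $t^{d-1}+1$.
By quasisymmetry, $|\xi'|>100$ when $|t|=R_2$, provided $R_2$ was chosen large.

Let $\La'$ be the component of $\{|AB^{d-1}|<100^{d-1}\}$ containing
$\xi_0=\Upsilon(\Xi(0))$. Since $\chi$ is continuous, $\La'$ is compactly
contained in $\{|t|<R_2\}$. It is simply connected by the Maximum Principle. So
$\xi'$ is a well defined proper map $\La'\to\D_{100}$. Its only zero is $\xi_0$,
because $\chi$ is injective on $\MM(g)$. This zero is simple, because near
$\xi_0$ the homeomorphism $\chi$ preserves the multiplier of the attracting
cycle, which is comparable to both $\xi'^{\,d-1}$ and $t^{d-1}$. Thus $\xi'$ is
conformal. The remaining assertions follow from Lemma~\ref{straight}.
\end{proof}

\subsection{Little Julia sets}

Let $\La$ be an $(R_1,\eps_1)$-window of period $N$ of the family $f_c$, and let
$c\in\MM_\La$, $f=f_c$. We write $\ar(c)$ for the area of the filled Julia set of
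the return map. Let $K_N\ni0$ be the corresponding set in the plane of $f$, and
put
\[
 K_l=f^l(K_N)\quad(1\le l\le N),\qquad \KK=\textstyle\bigcup_l K_l .
\]
The set $\KK$ contains the postcritical set. Let $V_N=\{|\beta z|<10\}$ and
$\hat V_N=\{|\beta z|<20\}$, and let $V_l\subset\hat V_l$ be their univalent
pullbacks containing $K_l$. By the Koebe Theorem, $V_l$ contains a neighborhood
of $K_l$ of radius $\asymp\diam K_l$. We have
\begin{equation}\label{preim}
 f^{-1}(V_1)\subset V_N,\qquad
 f^{-1}(V_{l+1})=V_l\sqcup\textstyle\bigsqcup_\nu\nu V_l\quad(1\le l<N).
\end{equation}

\begin{lem}\label{separate}
If $R_1$ is large, then $\hat V_l$ meets no $K_m$ with $m\ne l$, and contains no
fixed point of $f$. For $l<N$, the disks $\nu\hat V_l$ are disjoint from $\KK$
and contain no fixed point.
\end{lem}

\begin{proof}
Suppose $K_m$ meets $\hat V_l$. Then $\dist(K_m,K_l)\lesssim\diam K_l$.
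Exchanging $l$ and $m$ if necessary, we may also assume that
$\diam K_m\le\diam K_l$. By the Koebe Theorem, $K_{m'}=f^{N-l}(K_m)$, where
$0<m'<N$, lies in a disk $\{|\beta z|<R'\}$ with bounded $R'$.

Some point of $K_{m'}$ is sent to $0$ by $f^{N-m'}$, so it is critical for $f^N$.
The only critical point of $f^N$ in that disk is $0$. Hence $0$ has period less
than $N$, and $f^N$ has local degree at least $d^2$ at $0$, a contradiction.

A fixed point in $\hat V_l$ would lie in $K_N$, and hence in every $K_m$. The
last assertion follows by applying $f$.
\end{proof}

We fix $R_1$ and $\eps_1$ so that both lemmas hold.

\section{Multipliers of postcritically finite maps}\label{sec:mult}

\subsection{Proof of Theorem \ref{multiplier}}

Let $X=\hat\C\sm P$ and $X'=f^{-1}(X)\subsetneq X$, with their hyperbolic metrics
of curvature $-1$. Let $\Hyp=\{\tau=x+iy:x>0\}$, with the metric $|d\tau|/x$.
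Choose a universal covering $\pi:\Hyp\to X$ for which the translation by $2\pi i$
corresponds to a simple loop around $\alpha$. The covering $f:X'\to X$ is
univalent near $\alpha$. So there is a $2\pi i$-periodic universal covering
$\pi':\Hyp\to X'$, tending to $\alpha$ as $x\to\infty$, with $f\circ\pi'=\pi$.

Lifting the inclusion $X'\subset X$, we get $\pi'(\tau)=\pi(\tau+w(\tau))$, where
$w$ is periodic and tends to $\log\la$ as $x\to\infty$. By the Schwarz Lemma,
$v=\Re w$ is positive. Its mean over a period of any vertical line is
$\eps=\log|\la|$. Harnack's inequality gives
\begin{equation}\label{harnack}
 |w'|\le v/x,\qquad v\le\eps(1+2/x).
\end{equation}

Let $\{x>\delta\}$ be the largest half-plane on which $\pi$ is injective modulo
$2\pi i$. Its image has area $2\pi/\delta$, while $X$ has area $2\pi(k-2)$. So
$\delta\ge1/k$. Also $\delta\le2\pi$, since a cusp neighborhood of area $1$ is
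always embedded. It suffices to prove that $\eps\gtrsim\delta^2$, and we may
assume that $\eps<\delta^2/25$.

There are two points $\tau_1,\tau_2$ on the line $x=\delta$, distinct modulo
$2\pi i$, with $\pi(\tau_1)=\pi(\tau_2)$. By \eqref{harnack}, $|w'|<1$ on
$\Hyp_0=\{x>\delta/2\}$, so $\tau+w(\tau)$ is injective there modulo $2\pi i$.
This map sends $\tau_1$ and $\tau_2$ into $\{x>\delta\}$. Hence
$\pi'(\tau_1)\ne\pi'(\tau_2)$.

Put $Y=\pi(\Hyp_0)$ and $Y'=\pi'(\Hyp_0)\subset Y$. The map $f:Y'\to Y$ is a
surjective local isometry from the metric of $X'$ to that of $X$. The balls of
radius $1/2$ around $\tau_1$ and $\tau_2$ lie in $\Hyp_0$ and have the same image
under $\pi$. By uniqueness of path lifting, each point of this image has at least
two preimages in $Y'$. The image has area at least an absolute constant $a>0$,
because each ball contains a ball of radius $1/4$ in $\{x>\delta\}$, and
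$\delta\le2\pi$. Therefore
\[
 a\le\area_{X'}Y'-\area_XY\le\area_{X'}Y'-\area_XY'.
\]
The norm of the inclusion $X'\to X$ at $\pi'(\tau)$ is
$|1+w'|\,x/(x+v)\ge1-2v/x$. Consequently
\[
 a\le\int_{\delta/2}^\infty\int_0^{2\pi}\frac{4v}{x}\,\frac{dy\,dx}{x^2}
  =\frac{16\pi\eps}{\delta^2}. \eqno\square
\]

\subsection{Crossing the boundary of the main component}

Let $p/q\in[1/3,2/3]$ be a reduced fraction. Introduce the parameter $s$ by
\[
 c=c(\theta),\qquad \log\la:=2\pi i\theta=2\pi ip/q+s/q^2 .
\]
We write $f_s$, $\alpha(s)$ and $x_k(s)$ for the corresponding objects. Put
$\kappa_0=\kappa/49$ and $\Om=\{\Re s<\kappa_0\}$.

\begin{lem}\label{motion}
There are holomorphic motions $h_s$, $h'_s$ of $\C$ over $\Om$, based at $s=-1$,
such that
\begin{equation}\label{lift}
 f_s^q\circ h'_s=h_s\circ f_{-1}^q .
\end{equation}
Both send $\alpha(-1)$ to $\alpha(s)$. They send $x_k(-1)$ to $x_k(s)$ for
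$0\le k\le4q$ and $1\le k\le3q$ respectively. Their dilatations are bounded on
compact subsets of $\Om$, independently of $p/q$.
\end{lem}

\begin{proof}
Suppose two of the points $x_0,\dots,x_{4q},\alpha$ coincide. Together with
$\infty$ they then form an invariant set of at most $7q$ points, and
Theorem~\ref{multiplier} gives $\Re s\ge\kappa_0$. So these points move
holomorphically over $\Om$. S\l odkowski's theorem \cite{S} extends this motion
to a motion $h_s$ of $\C$. The critical values of $f_s^q$ are $x_1,\dots,x_q$, so
$h_s$ lifts to $h'_s$.
\end{proof}

\begin{lem}\label{satellite}
For every $t>0$ there is $s$ with $|s|\le t$ such that $f_s$ has an attracting
cycle of period $q$ with multiplier $e^{-t}$.
\end{lem}

\begin{proof}
Near $s=0$, the map has the normal form $\la z(1+Az^q+\dots)$ at $\alpha$, with
$A\ne0$. So the cycle of period $q$ born from $\alpha$ has multiplier
$1-s+O(s^2)$. The multiplier map of a hyperbolic component is a covering over
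$\D\sm\{0\}$. Hence the parameter $s(t)=t+O(t^2)$ with multiplier $e^{-t}$
continues to the half-plane $\Re t>0$. There $\Re s(t)>0$, since $\alpha$ is
repelling. Julia's Lemma, applied to $1/s$ as a function of $1/t$, gives
$\Re(1/s)\ge\Re(1/t)$.
\end{proof}

\section{Rescaled limits}\label{sec:limits}

\subsection{The attracting base}

Let $s=-1$. There is a Jordan disk $U\ni\alpha$ and a homeomorphism
$\psi:\bar\D\to\bar U$, conformal inside, with $\psi(\la w)=f_{-1}(\psi(w))$ and
$\psi(1)=0$; see \cite[\S8]{Mi}. On $U$ we use the coordinate $\zeta=q\log w$
modulo $2\pi iq$. We call $-\Re\zeta$ the \emph{depth} of a point; $\alpha$ has
infinite depth. The map $f_{-1}^q$ acts by $\zeta\mapsto\zeta-1$, and $x_k$ sits
at
\[
 \zeta=-k/q+2\pi ikp .
\]
These points are $1$-separated. Any $q$ consecutive ones lie on the $q$ rays
$\Im\zeta\in2\pi\Z$, one on each.

A continuum $E$ in the plane of $f_s$ is \emph{$M$-tame} if
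\begin{itemize}
\item it contains $x_k$ and $x_{k+q}$ for some $k\in[q/2,2q]$, and
\item its $(\diam E/M)$-neighborhood contains at most $M$ of the points
$x_1,\dots,x_{3q}$.
\end{itemize}
By quasisymmetry, $h_s$, $h'_s$ and their inverses preserve tameness, with a
controlled change of $M$. Any point of $U$ of depth $T\ge1$ can be joined to some
$x_k$ and $x_{k+q}$, $q<k\le2q$, by a path of $\zeta$-length $O(T)$ that stays at
depth at least $1$. By the Koebe Theorem, such a path is $M(T)$-tame.

\begin{lem}\label{tame}
Let $E$ be $M$-tame in the plane of $f_{-1}$, and let $q$ be large in terms of
$M$. Then every $z\in E\cap U$ of depth at least $1/2$ has bounded depth and
satisfies $\dist(z,\di U)\asymp\diam E$. The constants depend only on $M$.
\end{lem}

\begin{proof}
Put $\delta(z)=\dist(z,\di U)$. If $\delta(z)$ were much larger than $\diam E$,
then $x_k$ and $x_{k+q}$ would be close in the hyperbolic metric of $U$, which
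they are not.

The segment from $z$ to the nearest point of $\di U$ contains a point $z'$ of
depth $1/2$, and $\delta(z')\le\delta(z)$. There are $M+1$ points $x_m$,
$q<m\le2q$, at bounded hyperbolic distance from $z'$. By the Koebe Theorem they
lie within $O(\delta(z))$ of $z$. Tameness now gives $\delta(z)\gtrsim\diam E$.

If $z$ has depth greater than $3$, then some subcontinuum of
$E\cap\{\depth\ge3\}$ joins $z$ to depth $3$. By the above, it is covered by
boundedly many disks $\D(y,\delta(y)/2)$. So its hyperbolic diameter is bounded,
and so is the depth of $z$.
\end{proof}

\begin{lem}\label{deep}
Given $T\ge1$ and a compact set of parameters $s\in\Om$, there is $T'$ such that
for large $q$,
\[
 f_s^q\bigl(h_s\{\depth>T'\}\bigr)\subset h_s\{\depth>T\}.
\]
\end{lem}

\begin{proof}
The curve $\{\depth=T\}$ is covered by tame continua. Hence so is its image under
$\Theta=h_s^{-1}\circ h'_s$. By Lemma~\ref{tame}, this image misses
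$\{\depth>T'\}$ for some $T'$. Since $\Theta$ fixes $\alpha$, we get
$\{\depth>T'\}\subset\Theta\{\depth>T\}$. Now apply \eqref{lift}.
\end{proof}

\subsection{The limiting family}

Fix a sequence of reduced fractions $p_n/q_n\in[1/3,2/3]$ with $q_n\to\infty$. We
usually omit $n$, and we pass to subsequences without further mention.

We choose the place at which to rescale by means of a lemma of Benjamini and
Schramm \cite[Lemma 2.3]{BS}. Let $\PP\subset\C$ be finite, let $x\in\PP$, and
let $r$ be the distance from $x$ to $\PP\sm\{x\}$. Call $x$
\emph{$(\delta,m)$-supported} if $\D(x,r/\delta)$ contains at least $m$ points of
$\PP$ outside every disk of radius $\delta r$. The lemma says that for
$0<\delta<1$ and $m\ge2$, the proportion of such points is at most $C(\delta)/m$.

Apply this to $\PP=\{x_1,\dots,x_{4q}\}$ at $s=-1$. Choose numbers $m_k$ with
$\sum_{k\ge2}C(1/k)/m_k<1/10$. Then there is $j=j_n\in[q/2,q]$ such that $x_j$ is
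not $(1/k,m_k)$-supported for any $k$. For this point, $r\asymp|x_{j+q}-x_j|$ by
the Koebe Theorem. Put
\[
 A_s(z)=\frac{z-x_j(s)}{x_{j+q}(s)-x_j(s)},\qquad
 G_{n,s}=A_s\circ f_s^q\circ A_s^{-1}.
\]
The sets $A_{-1}(\PP)$ converge to a closed set $\Sigma\subset\C$. By the choice
of $j$, there is at most one \emph{exceptional point} $e\in\C$ such that the
number of their points near $e$ is unbounded. In particular, $\Sigma$ is
countable.

By a diagonal argument, we may assume that on each disk from a countable basis the
maps $G_{n,-1}$ either converge or have suprema tending to $\infty$. Let $W$ be
the component containing $0$ of the open set where they converge, and let $G$ be
the limit. The next lemma shows that $W$ exists. By the Maximum Principle, it is
simply connected.

\begin{lem}\label{limit}
There is a univalent map $\Psi:\{\Re\zeta<1/2\}\to W$ with $\Psi(0)=0$ and
$G(\Psi(\zeta))=\Psi(\zeta-1)$. The map $G$ has a critical point $\om\in W$ of
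local degree $d$ with $G(\om)=0$. It is a limit of critical points $\om_n$ of
$G_{n,-1}$, of local degree $d$, such that $G_{n,-1}(\om_n)=0$.
\end{lem}

\begin{proof}
The maps $\Psi_n(\zeta)=A_{-1}\psi(\la^je^{\zeta/q})$ send $0$ to $0$ and $-1$ to
$1$. They are eventually univalent on any compact subset of the half-plane. So
they converge to a univalent map $\Psi$ with the stated properties.

Let $Q$ be the $1/4$-neighborhood of $[-1,0]$. The only critical value of
$G_{n,-1}$ in $\Psi_n(Q)$ is $0$, which corresponds to $x_j$. Let $Q_n$ be the
component of $G_{n,-1}^{-1}(\Psi_n(Q))$ containing $0$. The arc
$\psi([e^{-1/q},1])$ joins $x_q$ to the critical point, and $f_{-1}^j$ maps it
onto the arc $\Psi_n([-1,0])$, up to the rescaling. So the pullback passes
through the critical point exactly once, and $Q_n$ covers $\Psi_n(Q)$ with degree
$d$.

Thus there are conformal maps $\rho_n:\{\eta:\eta^d\in Q\}\to Q_n$ with
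$G_{n,-1}(\rho_n(\eta))=\Psi_n(\eta^d)$. Near one solution of $\eta^d=-1$ we have
$\rho_n(\eta)=\Psi_n(\eta^d+1)$. Hence the $\rho_n$ converge to a univalent map,
and we take $\om_n=\rho_n(0)$.
\end{proof}

The motions $A_sh_sA_{-1}^{-1}$ and $A_sh'_sA_{-1}^{-1}$ fix $0$ and $1$. They
converge to holomorphic motions $\Bh_s$ and $\Bh'_s$ over $\Om$. By \eqref{lift},
the maps $G_{n,s}$ converge, locally uniformly in both variables, to the
holomorphic family
\[
 G_s=\Bh_s\circ G\circ(\Bh'_s)^{-1}\quad\text{on } W_s=\Bh'_s(W).
\]
Put $\Sigma_s=\Bh_s(\Sigma)$, $e(s)=\Bh_s(e)$ and $\om(s)=\Bh'_s(\om)$. The point
$\om(s)$ is the limit of critical points $\om_n(s)$ of $G_{n,s}$, whose critical
value corresponds to $x_j(s)$. It follows that $f_s^{q-j}\circ A_s^{-1}$ sends
$\om_n(s)$ to $0$ and is univalent on a definite neighborhood of it.

\subsection{Inverse branches}

\begin{lem}\label{islands}
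Let $D\Subset\C\sm\Sigma$ be a Jordan disk.

{\rm(i)} If $z\in W$ and $G(z)\in D$, then $G$ has a univalent inverse branch
$D\to W$ whose image contains $z$.

{\rm(ii)} For every $y\in\di W$ there is a sequence of such branches converging
to the constant $y$, locally uniformly on $D$.
\end{lem}

\begin{proof}
(i) For large $n$, the disk $D$ contains no critical value of $G_{n,-1}$. The
inverse branches through $z$ converge to a univalent map. On its image the maps
$G_{n,-1}$ are locally bounded, so this image lies in $W$.

(ii) Suppose $z_k\to y'\in\di W$ and $G(z_k)$ converges to a point of $D$. The
branches through the $z_k$ omit $y'$, so they converge to $y'$ by the Koebe
Theorem. It is therefore enough to fix $b\in D$ and to show that $G^{-1}(b)$
accumulates at $y$.

Assume that a disk $B\ni y$ misses $G^{-1}(b)$. Any point of $\C\sm\Sigma$ lies
together with $b$ in a Jordan disk compactly contained in $\C\sm\Sigma$. By the
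previous remark, all cluster values of $G$ at $B\cap\di W$ thus belong to the
countable compact set $\Sigma\cup\{\infty\}=\{e_1,e_2,\dots\}$. The function
\[
 u(z)=\sum_k2^{-k}\log\Bigl|\frac1{z-b}-\frac1{e_k-b}\Bigr|
\]
is subharmonic on $\hat\C\sm\{b\}$ and equals $-\infty$ on this set. So
$u\circ G$, extended by $-\infty$ to $B\sm W$, is subharmonic on $B$. It is not
identically $-\infty$, so $B\sm W$ is polar. But $W$ is simply connected, so
$B\sm W$ contains a nontrivial continuum. This is a contradiction.
\end{proof}

\section{Construction of the windows}\label{sec:windows}

\subsection{Statement}

\begin{prop}\label{windows}
There is $C$ such that for every reduced fraction $p/q\in[1/3,2/3]$ with
$q\ge C$, the family $f_c$ has an $(R_1,\eps_1)$-window $\La=\La(p/q)$ with the
following properties.

{\rm(W1)} In the coordinate $s$, the copy $\MM_\La$ has diameter at least $1/C$,
and
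\[
 \La\subset\{|s|\le C,\ 1/C\le\Re s\le\kappa_0-1/C\}.
\]

{\rm(W2)} For $c\in\MM_\La$, each $K_l$ lies in a $C$-tame continuum of diameter
at most $C\diam K_l$.
\end{prop}

It suffices to show that every sequence $p_n/q_n$ with $q_n\to\infty$ has a
subsequence along which this holds with a common $C$. So we keep the setting of
\S\ref{sec:limits}. The proof occupies \S\S\ref{ss:active}--\ref{ss:position}.

\subsection{An active parameter}\label{ss:active}

Let $u_1(s)=0=G_s(\om(s))$, and let $u_{l+1}(s)=G_s(u_l(s))$ whenever
$u_l(s)\in W_s$.

\begin{lem}\label{plus}
There is $s_+\in\Om$ at which the $u_l$ converge to an attracting fixed point in
$W_{s_+}$. At this parameter no $u_l$ is critical, and no point of $\Sigma_{s_+}$
has $\om(s_+)$ in its forward orbit.
\end{lem}

\begin{proof}
Take the parameters given by Lemma~\ref{satellite} with $t=\kappa_0/2$, and let
$s_+$ be their limit. Let $B_n\ni0$ be the rescaled component of the immediate
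basin that contains $x_j$. On $B_n$, the rescaled $q$-th iterate is conformally
conjugate to a unicritical Blaschke product of degree $d$ with multiplier
$e^{-t}$, and $0$ is its critical value.

These Blaschke products form a compact family, and their critical orbits are
infinite. The conjugacies send the first two points of this orbit to $0$ and $1$.
So they converge to a univalent map, whose image lies in $W_{s_+}$. This proves
the first two assertions, and shows that the $u_l(s_+)$ are distinct.

Suppose $G_{s_+}^m(y)=\om(s_+)$ for some $y\in\Sigma_{s_+}$ and $m\ge0$. Then
$G_{s_+}^{m+1}(y)=u_1$, so $y$ is not one of the $u_l$. Hence $y$ is a limit of
rescaled points $x_k$ with $k\not\equiv j \bmod q$. It follows that the rescaled
point $x_{k+(m+1)q}$ lies in $B_n$ for large $n$. But it belongs to another
component of the basin.
\end{proof}

Call $s$ \emph{passive} if all the $u_l$ are defined and form a normal family in
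a neighborhood of $s$. The parameter $s_+$ is passive. Let $\OO$ be its component
in the passive set.

\begin{lem}\label{active}
$\OO\ne\Om$.
\end{lem}

\begin{proof}
Otherwise the functions $u_{l+1}-u_l$ are locally uniformly bounded on $\Om$.
They decay exponentially near $s_+$. By the Two Constants Theorem, they decay
exponentially at $s=-1$ as well. But $u_l(-1)=\Psi(1-l)$, and the Koebe Theorem
gives $|u_{l+1}(-1)-u_l(-1)|\gtrsim l^{-3}$.
\end{proof}

We will use a standard fact on holomorphic motions. Let $y\mapsto b_y(s)$ be a
holomorphic motion of a perfect set over a disk. Let $u$ be a holomorphic
function whose graph meets that of some $b_y$ and coincides with none. Then
\emph{there are uncountably many $s$ at which some $u-b_y$ has a simple zero}.
Indeed, extend the motion to $\C$. The map sending $s$ to the label $y$ of the
leaf through $(s,u(s))$ is nonconstant and quasiregular (see \cite[Ch.~IV]{DH}).
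So it is open with a discrete branch set, and its local degree is the order of
the zero.

\begin{lem}\label{config}
There are $s_1\in\Om$, $l\ge1$, a neighborhood $\Delta\times D$ of
$(s_1,\om(s_1))$, a holomorphic function $b$ on $\Delta$, and univalent inverse
branches $\gamma_{k,s}:D\to\C$ of iterates $G_s^{m_k}$, holomorphic in
$s\in\Delta$, such that:

{\rm(i)} $u_l$ is defined on $\Delta$, the function $u_l-b$ has a simple zero at
$s_1$, and $u_1(s_1),\dots,u_{l-1}(s_1)$ are not critical for $G_{s_1}$;

{\rm(ii)} $\gamma_{k,s}\to b(s)$ and $m_k^2\,\gamma'_{k,s}\to0$ uniformly on
$\Delta\times D$ as $k\to\infty$.
\end{lem}

\begin{proof}
Take $s_0\in\Om\cap\di\OO$ and a small disk $\Delta_0\ni s_0$. Note that $s_0$ is
not passive.

\emph{Case $W\ne\C$.} If $u_l(s)\in W_s$ for all $l$ and all $s\in\Delta_0$, then
the $u_l$ omit two holomorphically moving points. By Montel's Theorem, $s_0$
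would be passive. So there is a first $l$ with $u_l(s)\notin W_s$ for some
$s\in\Delta_0$. On the other hand, $u_l(s)\in W_s$ on $\Delta_0\cap\OO$. Hence
the above fact applies to $u_l$ and the motion $\Bh'_s$ of $\di W$.

By Lemma~\ref{plus} and the Identity Theorem on $\OO\cup\Delta_0$, there are only
countably many $s\in\Delta_0$ such that $\om(s)\in\Sigma_s$ or one of
$u_1(s),\dots,u_{l-1}(s)$ is critical. Choose $s_1$ outside this set so that
$u_l-b$ has a simple zero at $s_1$, where $b(s)=\Bh'_s(y)$ for some $y\in\di W$.
Apply Lemma~\ref{islands}(ii) to a disk around $\Bh_{s_1}^{-1}(\om(s_1))$, and
transport the branches by the two motions. This gives (ii) with $m_k=1$.

\emph{Case $W=\C$.} Now the $G_s$ are nonlinear entire functions. By the Ahlfors
Five Islands Theorem (see \cite{B}), there is a disk $D_0$ and two inverse
branches of an iterate of $G_{s_0}$ that map $D_0$ onto disks with disjoint
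closures inside $D_0$. These branches persist over $\Delta_0$, if it is small.
They define a holomorphically moving repelling Cantor set $\{b_y(s)\}$.

By Montel's Theorem, the graph of some $u_l$ meets that of some $b_y$. It
coincides with none, since otherwise $s_0$ would be passive. As in the first
case, choose $s_1$ and $b=b_y$ so that (i) holds and $\om(s_1)$ is not in the
forward orbit of $\Sigma_{s_1}$.

By Lemma~\ref{islands}(i), all backward orbits of $\om(s_1)$ are unramified, and
$\om(s_1)$ is not an omitted value. It is not fixed either, so it is not an
exceptional value in the sense of Fatou. Since $D_0$ meets the Julia set, it
contains an iterated preimage of $\om(s_1)$. Compose the corresponding local
inverse branch with the contracting branches given by the first $k$ symbols of
the address of $y$. The derivative decays exponentially in $k$, while $m_k$ grows
linearly.
\end{proof}

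\subsection{The cascade}

We follow \cite{M2}. Write
\begin{align*}
 G_s^l(\om(s)+z)&=u_l(s)+a(s)z^d(1+O(z)),\\
 \gamma_{k,s}(\om(s)+z)&=b_k(s)+\mu_k(s)z(1+O(z)).
\end{align*}
Here $a(s_1)\ne0$, and the second error term is uniform in $k$ by the Koebe
Theorem. For large $k$, the function $u_l-b_k$ has a simple zero $s^k\to s_1$.
Its derivative $v_k$ there tends to a nonzero limit. Define $t_k$ by
$t_k^{d-1}=\mu_k(s^k)/a(s^k)$, and substitute
\[
 z=t_kZ,\qquad s=s^k+\mu_k(s^k)\,t_k\,\xi/v_k .
\]
Since $|\mu_k|<1$, Harnack's inequality gives
$|(\log\mu_k)'|\lesssim\log(1/|\mu_k|)$ near $s_1$. Hence
$\mu_k(s)/\mu_k(s^k)\to1$ for bounded $\xi$. It follows that
\[
 t_k^{-1}\bigl(G_s^{l+m_k}(\om(s)+t_kZ)-\om(s)\bigr)\longrightarrow Z^d+\xi
\]
locally uniformly on $\C^2$.

Fix a large $k$, and then let $n$ be large. The same approximation holds for
$G_{n,s}^{l+m_k}$ around $\om_n(s)$. Conjugate by $f_s^{q-j}\circ A_s^{-1}$,
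which is almost affine at the scale $t_k$ by the Koebe Theorem. We obtain an
$(R_1,\eps_1)$-window $\La=\La_n$ of period $N=(l+m_k)q$.

In the coordinate $s$, its copy has diameter $\asymp|\mu_k(s^k)t_k|$, which does
not depend on $n$. At its center, Theorem~\ref{multiplier} gives
$\Re s\gtrsim(l+m_k)^{-2}$. By Lemma~\ref{config}(ii), this lower bound is much
larger than the diameter of $\La$. This proves (W1).

\subsection{Position of the little Julia sets}\label{ss:position}

It is enough to check (W2) along a subsequence of an arbitrary sequence
$s_n\in\MM_{\La_n}$. Let $s_n\to s$ and $f=f_{s_n}$.

The rescaled sets $A_{s_n}(K_m)$ with $m\equiv j\bmod q$ converge to finitely
many nontrivial continua in $W_s$, which $G_s$ permutes. Their union contains $0$
and $1$. It does not contain $e(s)$, since by Lemma~\ref{separate} each $V_m$
contains at most four of the points $x_1,\dots,x_{4q}$. So we can choose
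connected open sets
\[
 \NN\Subset\hat\NN\Subset W_s\sm G_s^{-1}(e(s))
\]
such that $\NN$ contains these continua.

For $0\le r<q$, let $F_r=f^r\circ A_{s_n}^{-1}$ and $E_r=F_r(\bar\NN)$. The maps
$G_{n,s_n}$ have bounded valence on $\hat\NN$, and they factor through the $F_r$.
So the $F_r$ have bounded valence too. By Montel's theory of quasinormal
families, they form a precompact family with nonconstant limits, after
normalization by affine maps of the target. This has two consequences.

First, each $K_m$ is the image under some $F_r$ of one of the above rescaled
sets. So $K_m\subset E_r$ and $\diam K_m\asymp\diam E_r$.

Second, $F_r(\hat\NN)$ contains a neighborhood of $E_r$ of radius
$\asymp\diam E_r$. If $x_m\in F_r(\hat\NN)$ with $1\le m\le3q$, then the rescaled
point $x_{m+q-r}$ lies in $G_{n,s_n}(\hat\NN)$. This set stays in a compact
subset of $\C\sm\{e(s)\}$, so there are boundedly many such $m$.

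Since $E_r$ contains $x_{j+r}$ and $x_{j+r+q}$, it is tame. This completes the
proof of Proposition~\ref{windows}. \qed

\subsection{Landing}

Let $c\in\MM_{\La(p/q)}$, with $q$ large, and let $f=f_c=f_s$. By (W1), the fixed
point $\alpha$ is repelling. Let $\EE:\C\to\C$ be its linearizing map in the
logarithmic coordinate:
\[
 \EE(\tau+\log\la)=f(\EE(\tau)),\qquad
 \EE(\tau)=\alpha+e^\tau+O(e^{2\tau})\quad\text{as }\Re\tau\to-\infty .
\]
It is $2\pi i$-periodic, and it is a covering over $\C\sm(\KK\cup\{\alpha\})$. On
any simply connected domain that contains $\alpha$ and misses $\KK$, the Koenigs
coordinate $\phi$ is univalent, and $\EE\circ\log\phi$ is the identity. Let $\LL$
be the lattice generated by $2\pi i$ and $\log\la$.

By (W2) and Lemma~\ref{tame}, there is a bounded $T\ge1$ such that
\[
 \Pi=h_s\{\depth>T\}\quad\text{is disjoint from }\KK .
\]

\begin{prop}\label{landing}
There is a compact set $H\subset\C$ with the following properties.

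{\rm(i)} $\EE(H)=\nu K_l$ for some $\nu$ and some $l<N$.

{\rm(ii)} The set $H+\LL$ has density $\gtrsim\ar(c)$ in every disk of radius at
least $C'/q$, where $C'$ is bounded.

{\rm(iii)} For all integers $t\ge0$, every point of $\EE(H-t\log\la)$ is at
bounded distance from $\Pi$ in the hyperbolic metric of $\C\sm\KK$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $y_0$ minimize $|\phi|$ on the curve
$\Gamma=h_s\{\depth=2T\}$, and put $\tau_0=\log\phi(y_0)$. Then $\EE$ maps the
half-plane $\{\Re\tau<\Re\tau_0\}$ inside $\Gamma$, injectively modulo $2\pi i$.
Let $\tau_1=\tau_0-s/q$ and $y=\EE(\tau_1)$. Since $f^q(y)=y_0$,
Lemma~\ref{deep} shows that $h_s^{-1}(y)$ has bounded depth.

Join $h_s^{-1}(y)$ to some $x_k$ and $x_{k+q}$, $q<k\le2q$, by a path of bounded
$\zeta$-length at depth at least $1$. Let $\sigma$ be the image of this path
under $h_s$, and let $\varrho=\diam\sigma$. By quasisymmetry and the Koebe
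Theorem, $\dist(y,\Gamma)\lesssim\varrho$ and $\dist(y,\KK)\gtrsim\varrho$. Apply
the Koebe $1/4$-Theorem to $\EE$ on $\D(\tau_1,\Re s/q)$. Since $\Re s\ge1/C$, we
get
\begin{equation}\label{deriv}
 |\EE'(\tau_1)|\lesssim q\varrho .
\end{equation}

\emph{Step 2.} A neighborhood of $\sigma$ of radius $\asymp\varrho$ lies in
$h_s\{\depth\ge1/2\}$ and avoids $\alpha$. By (W2), Lemma~\ref{tame} and
quasisymmetry, every $K_m$ that meets this neighborhood has diameter
$\asymp\varrho$.

The path $\sigma$ ends in $\KK$. Follow it from $y$ until its distance from $\KK$
first equals $\eta\varrho$, where $\eta$ is a small definite constant. This part
of $\sigma$ is covered by a chain of boundedly many disks of radius
$\eta\varrho/4$, centered on it, and the last disk lies in some $V_m$. Continue
the branch $y\mapsto\tau_1$ of $\EE^{-1}$ along the chain. By \eqref{deriv} and
the Koebe Theorem, we obtain a disk $B$ of radius $\gtrsim1/q$ with
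$\EE(B)\subset V_m$.

\emph{Step 3.} As $t\to\infty$, the sets $\EE(B-t\log\la)$ tend to $\alpha$,
which lies in no $\hat V_l$. By \eqref{preim}, one of them is contained in some
$\nu V_l$ with $l<N$. By Lemma~\ref{separate}, the corresponding branch of
$\EE^{-1}$ is univalent on $\nu\hat V_l$. Let $H$ be the image of $\nu K_l$ under
this branch. By the Koebe Theorem,
\[
 r:=\diam H\gtrsim1/q,\qquad \area H\gtrsim\ar(c)\,r^2 .
\]

The chain of Step 2 and the disk $\nu V_l$ have bounded hyperbolic diameter in
$\C\sm\KK$, and pullbacks by $f$ do not increase hyperbolic lengths. So each
point of $H-t\log\la$ is joined to the half-plane $\{\Re\tau<\Re\tau_0\}$ by a
path whose image under $\EE$ has bounded hyperbolic length. This proves (i) and
(iii).

\emph{Step 4.} Modulo $2\pi i$, the points $m\log\la$, $0\le m<q$, lie within
$C/q$ of the $q$ distinct multiples of $2\pi i/q$. Also $0<\Re\log\la\le C/q^2$.
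Hence the torus $\C/\LL$ has diameter $O(1/q)$. Let $A$ be its area. The
projection of $H$ to the torus has multiplicity $O(r^2/A)$, so its image has area
$\gtrsim\ar(c)A$. This gives (ii).
\end{proof}

\section{Positive area}\label{sec:area}

\subsection{Many windows with a bounded loss of area}

\begin{prop}\label{many}
There is a set $\FF$ of fractions with $\sum_{\FF}q^{-2}=\infty$ such that the
windows $\La(p/q)$, $p/q\in\FF$, are pairwise disjoint, and
$\area K(f_c)\gtrsim\ar(c)$ on their copies.
\end{prop}

\begin{proof}
For $\Im\theta>0$, consider Yoccoz's function
$u(\theta)=\lim\la^{-k}(x_k-\alpha)$. It is holomorphic and nonzero, and $|u|<4$
is the conformal radius of the maximal linearization disk. So $v=\log(4/|u|)$ is
a positive harmonic function, and $\int_0^1v(x+iy)\,dx$ is bounded for
$0<y\le1$.

For large $Q$, there are $\asymp Q^2$ reduced fractions in $[1/3,2/3]$ with
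$Q\le q\le2Q$, and they are $1/(4Q^2)$-separated. By Harnack's inequality, the
average of $v(p/q+i/(2\pi q^2))$ over these fractions is bounded. So for at least
half of them, the disk $U$ of \S\ref{sec:limits} contains a definite disk around
$\alpha$.

By (W1), a definite proportion of these fractions have pairwise disjoint windows.
Let $Q$ run through a geometric progression with a large ratio. By (W1) again,
windows belonging to different values of $Q$ are disjoint. Each $Q$ contributes a
definite amount to the series.

The map $h_s$ fixes $0$ and sends $\alpha(-1)$ to $\alpha(s)$. So for our
fractions, $\Pi$ contains a definite disk around $\alpha(s)$, on which $\phi$ is
univalent. Since $K(f_c)\supset\EE(H+\LL)$, Proposition~\ref{landing}(ii) and the
Koebe Theorem complete the proof.
\end{proof}

\subsection{A window that restores the area}

Let $\theta_*=(\sqrt5-1)/2$ and $f_*=f_{c(\theta_*)}$. By a theorem of Zhang
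\cite{Z}, the Siegel disk $S$ of $f_*$ is a quasidisk with $0\in\di S$. Fix
$\nu$. The quasidisk $\nu S$ is disjoint from $\bar S$, and $f_*(\nu S)=S$. The
next lemma is a version of an argument of McMullen \cite{M1}.

\begin{lem}\label{gap}
Let $y\notin\bar S$, with $r=\dist(y,S)$ small. Then there is a chain of
boundedly many disks of radius $\asymp r$, at distance $\gtrsim r$ from $S$, that
joins $y$ to a disk $B$ with the following property. Some iterate $f_*^m$ maps a
neighborhood of $\bar B$ univalently into $\nu S$, and $f_*^m(B)$ tends to $0$
uniformly as $r\to0$.
\end{lem}

\begin{proof}
Let $\Phi$ be a qc homeomorphism of $\C$ that conjugates $f_*|\bar S$ to a
rotation of $\bar\D$, with $\Phi(0)=1$. Put $t=|\Phi(y)|-1$. Since $\theta_*$ has
bounded type, there are $m\lesssim1/t$ and $z\in\di S$ with $f_*^m(z)=0$ and
$|\Phi(z)-\Phi(y)|\lesssim t$. Moreover, the points $\Phi(x_1),\dots,\Phi(x_m)$
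avoid a disk $\D(1,2t')$ with $t'\asymp t$.

So $f_*^m$ has an inverse branch $\gamma$ with $\gamma(0)=z$ and with bounded
distortion on $D=\Phi^{-1}(\D(1,t'))$. On $\di S$ this branch is a rotation in
the coordinate $\Phi$. By quasisymmetry, $\gamma(D)$ has diameter $\asymp r$ and
lies within $O(r)$ of $y$.

The set $D\cap\nu S$ contains a round disk of diameter $\asymp\diam D$. Its image
under $\gamma$ misses $\bar S$ and contains a disk of radius $\asymp r$. Let $B$
be the concentric disk of half that radius. The chain exists because the exterior
of a quasidisk is a uniform domain.
\end{proof}

\begin{prop}\label{restore}
Let $a_0=\frac12\area S$. For every $\delta>0$ there is a window $\La(p/q)$ such
that $\area K(f_c)\ge a_0$ whenever $c\in\MM_{\La(p/q)}$ and $\ar(c)\ge\delta$.
\end{prop}

\begin{proof}
Let $p/q$ run through the convergents of $\theta_*$, and let
$c\in\MM_{\La(p/q)}$ satisfy $\ar(c)\ge\delta$. All limits below are taken as
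$q\to\infty$, uniformly in $c$. Note that $f_c\to f_*$.

\emph{Step 1: confinement.} The map $f_*$ corresponds to a bounded, purely
imaginary parameter $s_*\in\Om$. The maps $h_s\circ h_{s_*}^{-1}$ are uniformly
qc, and they move each fixed point $x_k(s_*)$ of the critical orbit by $o(1)$.
This orbit is dense in $\di S$. By equicontinuity, the maps tend to the identity
on $\di S$. So $\{x_1(s),\dots,x_{4q}(s)\}$ tends to $\di S$ in the Hausdorff
metric.

It follows that continua with a bounded tameness constant have diameter $o(1)$
and lie near $\di S$. Hence $\KK\to\di S$ by (W2). For the same reason $\di\Pi$
lies near $\di S$, so $\Pi$ lies within $o(1)$ of $\bar S$. On compact subsets of
$\C\sm\bar S$, the hyperbolic metric of $\C\sm\KK$ converges to the complete
metric of $\C\sm\bar S$. By Proposition~\ref{landing}(iii), the set
\[
 Z=\bigcup_{t\ge0}\EE(H-t\log\la)\subset K(f_c)
\]
lies within $o(1)$ of $\bar S$. Its forward orbit is contained in $Z\cup\KK$, so
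it does too.

The coordinate $\phi$ is eventually univalent on each compact subset of $S$, and
converges to the linearizing coordinate of $f_*$. The set $\EE(H)=\nu K_l$
eventually misses each such compact set. So the translates of $H$ by $\LL$ that
are relevant there have the form $H-t\log\la$ with $t\ge0$, modulo $2\pi i$. By
Proposition~\ref{landing}(ii),
\begin{equation}\label{density}
 \liminf\ (\text{density of $Z$ in }D)\gtrsim\delta
 \quad\text{for every disk }D\Subset S,
\end{equation}
with a constant independent of $D$.

\emph{Step 2: disjoint traps.} There is $L$ such that
$\dist(f_c(z),S)\le L\dist(z,S)+o(1)$ on $\D_3$. Fix an integer $J$, and choose
small radii $r_1>\dots>r_J$ successively as follows.

By compactness, finitely many disks $B$ from Lemma~\ref{gap} serve all points $y$
with $r_k\le\dist(y,S)\le2Lr_k$. Let $A_k\subset\nu S$ be a compact neighborhood
of the corresponding sets $f_*^m(\bar B)$. Taking each radius small enough in
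terms of the previous ones, we make the $A_k$ pairwise disjoint.

Let $O$ be a neighborhood of $\bar S$ that misses all the $A_k$. Let $L_k$ be the
set of points of $K(f_c)$ whose orbit has a last point outside $O$, and this
point lies in $A_k$. The sets $L_k$ are pairwise disjoint and backward invariant.
For large $q$, the set $L_k$ contains $B\cap f_c^{-m-1}(Z)$ for each of the disks
$B$ at scale $r_k$. By \eqref{density}, it has density $\gtrsim\delta$ in each of
them.

\emph{Step 3: counting.} Let $z\in S\sm K(f_c)$, and let $y$ be the first point
of its orbit with $\dist(y,S)\ge r_k$. Then $\dist(y,S)\le2Lr_k$. The chain of
Lemma~\ref{gap} stays away from $\KK$, so it can be pulled back to $z$ with
bounded distortion. Thus $L_k$ has density $\gtrsim\delta$ in some disk centered
at $z$. By the Vitali Covering Lemma,
\[
 \area(S\sm K(f_c))\lesssim\delta^{-1}\area L_k\qquad(1\le k\le J).
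\]
The constant does not depend on $k$ or $J$. The $L_k$ are disjoint subsets of
$\bar\D_2$. Summing over $k$ gives $\area(S\sm K(f_c))\lesssim1/(\delta J)$. Now
take $J$ large.
\end{proof}

\subsection{Hausdorff dimension}

\begin{thm}\label{standard}
There is $\sigma_d>1$ such that in every standard family $g$ of degree $d$, the
parameters $\xi$ for which $g_\xi$ is a Feigenbaum map with $\area J(g_\xi)>0$
form a set of Hausdorff dimension at least $\sigma_d$.
\end{thm}

\begin{proof}
\emph{Choice of the windows.} Let $c$ belong to the copy of a window, and let
$f_{c'}$ be the straightening of the return map. By Lemma~\ref{straight} and the
Area Distortion Theorem \cite{A}, $\ar(c)\gtrsim(\area K(f_{c'}))^2$. So by
Proposition~\ref{many} there is $a_1>0$ such that, on the copies indexed by
$\FF$,
\begin{equation}\label{down}
 \area K(f_{c'})\ge a_0\ \Longrightarrow\ \area K(f_c)\ge a_1 .
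\end{equation}
By Proposition~\ref{restore}, there is one window $\La_0=\La(p_0/q_0)$ on whose
copy
\begin{equation}\label{up}
 \area K(f_{c'})\ge a_1\ \Longrightarrow\ \area K(f_c)\ge a_0 .
\end{equation}

\emph{Sizes.} By Lemma~\ref{persist}, each $\La(p/q)$ gives a window
$\Xi:\D_{100}\to\D_4$ in any standard family, and the return maps again form a
standard family. The copy $\MM_{\La(p/q)}$ has diameter $\asymp q^{-2}$ and lies
within $O(q^{-2})$ of $c(p/q)$. Compare it with the pair of points $c(p/q)$ and
$c(p/q+q^{-2})$. Quasisymmetry of $\Upsilon$ and Lemma~\ref{straight}(iii) show
that its image under $\Upsilon$ has diameter $\gtrsim q^{-2}$. By the Koebe
Theorem, $|\Xi'|\gtrsim q^{-2}$ on $\D_4$.

Starting from $g$, pass to the window $\La_0$, then to a window $\La(p/q)$ with
$p/q\in\FF$, and repeat. Each finite word $w$ in the alphabet $\FF$ gives a
standard family $g^w$, a univalent map $\Xi_w:\D_{100}\to\D_{100}$, and a copy
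$\MM_w=\Xi_w(\MM(g^w))$. These copies are nested, and those of distinct words of
the same length are disjoint.

Put $\ell_w=|\Xi_w'(0)|$. Since $\D_{1/10}\subset\MM(g^w)\subset\D_3$, the copy
$\MM_w$ has diameter $\asymp\ell_w$ and contains a disk of radius
$\asymp\ell_w$. By the Schwarz Lemma, $\ell_w\to0$ uniformly as the length of $w$
grows. By the Koebe Theorem, appending a letter $p/q$ multiplies $\ell_w$ by at
least
\[
 \rho_{p/q}=(C_1q_0^2q^2)^{-1}<1,
\]
where $C_1$ is independent of $g$, $w$ and $p/q$.

\emph{Dimension.} The series $\sum_\FF\rho_{p/q}$ diverges. Choose a finite set
$\FF_0\subset\FF$ with $\sum_{\FF_0}\rho_{p/q}>1$, and define $\sigma_d>1$ by
$\sum_{\FF_0}\rho_{p/q}^{\sigma_d}=1$. Let $\mathcal C$ be the Cantor set coded
by infinite words in $\FF_0$, and let $\mu$ be the Bernoulli measure on it with
these weights. Then $\mu(\MM_w)\le\ell_w^{\sigma_d}$.

Given a small $r$, stop each infinite word when $\ell_w$ first drops below $r$.
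The resulting copies are disjoint, and $\ell_w\asymp r$ for each of them, because
$\FF_0$ is finite. By comparison of areas, a disk of radius $r$ meets boundedly
many of them. So its measure is $O(r^{\sigma_d})$. The Mass Distribution
Principle shows that $\mathcal C$ has dimension at least $\sigma_d$.

\emph{Area.} At the center of $\MM_w$, the last renormalization straightens to
$z^d$, whose filled Julia set has area $\pi\ge a_0$. Apply \eqref{down} and
\eqref{up} alternately to the successive straightenings, going back to the top
level. We find that $\area K(f_{\chi(\xi)})\ge a_0$ at this center.

Every $\xi\in\mathcal C$ is a limit of such centers. The map $\chi$ is
continuous, and filled Julia sets depend upper semicontinuously on the parameter.
So $\area K(f_{\chi(\xi)})\ge a_0$ for all $\xi\in\mathcal C$.

For $\xi\in\mathcal C$, all the renormalizations we have constructed belong to
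standard families, and their relative periods come from a finite list. So $g_\xi$
is a Feigenbaum map. Its postcritical set lies in cycles of disjoint little Julia
sets of arbitrarily large period, so it contains no periodic point and no
periodic continuum. Hence all cycles are repelling, and $K(g_\xi)=J(g_\xi)$ by
Sullivan's theorem. This set is a qc image of $K(f_{\chi(\xi)})$, so it has
positive area.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rational}]
McMullen \cite[\S\S2--4]{M2} proved the following. In a holomorphic family of
rational maps, every open set meeting the bifurcation locus contains a parameter
disk on which some iterate, in suitable coordinates around a critical point, is
as close as we like to the family $z^d+\xi$ on a bidisk of any prescribed size.
Here $d\ge2$ is the local degree of this iterate at the critical point, and for
the family $f_c$ it is the degree of $f_c$. After an affine normalization this is
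a standard family, and Theorem~\ref{standard} applies.
\end{proof}

\section{Further comments and open problems}

\subsection{The exact dimension}
We have not determined the dimension of the set in Theorem~\ref{main}. The
constants in Proposition~\ref{windows} come from a compactness argument, so
$\sigma_d$ is not explicit. We do not know whether the dimension is less than
$2$. For $d=2$, the same question about the set of all Feigenbaum parameters is
raised in \cite{AL2}.

\subsection{Combinatorics}
Applying the proof of Theorem~\ref{standard} to the family $f_c$ itself, with
periodic words, gives examples with periodic combinatorics in every degree. Our
copies are primitive, but they need not be maximal, and they may lie inside
satellite copies. So for $d\ge3$ we do not obtain the stationary primitive
combinatorics that \cite{AL2} provides for $d=2$. The construction also says
nothing about real polynomials.

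\end{document}
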